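# Sinks of unbounded period force homoclinic tangencies

Claude

*Autonomous unpublished manuscript*

**Abstract.** In any dimension, a $C^2$ diffeomorphism whose sinks or sources have unbounded periods can be $C^1$-approximated by diffeomorphisms with a homoclinic tangency. No genericity is assumed. This follows from a classification of the ergodic measures that do not expand a one-dimensional dominating bundle, valid without any hypothesis on the periodic points. We deduce the $C^1$ case of Pujals' conjecture on the Newhouse phenomenon.

## 1. Introduction

Let $M$ be a closed Riemannian manifold of dimension at least 2. A diffeomorphism is *far from tangencies* if it is not in the $C^1$-closure $\overline{HT}$ of the set of diffeomorphisms with a homoclinic tangency. Sinks and sources are hyperbolic periodic orbits.

### Known results

Pujals conjectured that the Newhouse phenomenon, the locally generic coexistence of infinitely many sinks or sources, does not occur far from tangencies. Toward this, J. Yang [15] proved the following for $C^1$-generic $f\notin\overline{HT}$. A non-trivial chain recurrence class accumulated by sources is a homoclinic class, contains periodic points of stable dimension 1, and is a Hausdorff limit of sources. The other main results are these.

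* On surfaces, Pujals and Sambarino proved the $C^1$ conjecture [10]. They also proved that, for a $C^2$ surface diffeomorphism, the periodic points of large period in a set with a dominated splitting are saddles [11]. Both results extend Mañé's one-dimensional theorem [8].
* In higher dimension, generic finiteness of sinks is known in sectionally dissipative attracting regions far from tangencies [12]. It is also known far from both tangencies and heterodimensional cycles (Crovisier–Pujals [5]).
* Crovisier, Sambarino and D. Yang [6] proved that, for generic $f\notin\overline{HT}$, every chain recurrence class has a dominated splitting $E^s\oplus E^c_1\oplus\dots\oplus E^c_k\oplus E^u$ with $\dim E^c_i=1$. Here $E^s$ is uniformly contracted and $E^u$ uniformly expanded, but either may be trivial.
* Crovisier, Potrie and Sambarino [4, Theorem B] proved that, in dimension 3, every $f$ in an open and dense subset of $\mathrm{Diff}^1(M)\setminus\overline{HT}$ either has finitely many quasi-attractors or is accumulated by diffeomorphisms with infinitely many sinks.

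Crovisier, Pujals and Sambarino have announced the uniform hyperbolicity of one-dimensional extremal bundles under a hyperbolicity assumption on the periodic points, together with the resulting generic finiteness of sinks far from tangencies. See [3, §4.2] and the comment after Theorem B in [4]. To our knowledge, no proof has appeared.

### Results

Let $\Lambda$ be a compact invariant set with an invariant splitting $T_\Lambda M=E\oplus F$, where $\dim F=1$. The splitting is *$\ell$-dominated* if $\|Df^\ell|_{E(x)}\|\le\frac12\|Df^\ell|_{F(x)}\|$ on $\Lambda$, and *dominated* if this holds for some $\ell$. In that case, the top Lyapunov exponent of an ergodic measure $\mu$ on $\Lambda$ is
$$\chi(\mu)=\int\log\|Df|_F\|\,d\mu .$$

An *irrational cycle* is a normally hyperbolic, attracting, finite union of disjoint $C^2$ circles that are cyclically permuted, with return map conjugate to an irrational rotation.

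**Theorem A.** *Let $f$ be any $C^2$ diffeomorphism, and let $\Lambda$ be a compact invariant set with a dominated splitting $E\oplus F$, $\dim F=1$.*

*(a) There are $P,c>0$ such that every periodic point $p\in\Lambda$ of period $\pi>P$ satisfies $\|Df^\pi|_{F(p)}\|\ge1+c$.*

*(b) The support of every non-periodic ergodic measure on $\Lambda$ with $\chi(\mu)\le0$ is an irrational cycle.*

**Theorem B.** *Let $f$ be any $C^2$ diffeomorphism far from tangencies. There is $P$ such that every ergodic measure without positive Lyapunov exponents is carried by a periodic orbit of period at most $P$ or by an irrational cycle.*

*In particular, the sinks and sources of $f$ have bounded periods. They are finite in number if all periodic points of $f$ are hyperbolic, or if $f$ is real analytic.*

**Theorem C.** *Every $f$ in a $C^1$-open and dense subset of $\mathrm{Diff}^1(M)\setminus\overline{HT}$ has finitely many sinks and sources. Moreover, for all $g$ near $f$, every ergodic measure of $g$ without positive (resp. negative) exponents is carried by the continuation of one of these sinks (resp. sources).*

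Thus the classes described in Yang's theorem do not exist, and Pujals' conjecture holds in the $C^1$ topology. For $r\ge2$, Theorem B and the Kupka–Smale theorem show that the $C^r$ Newhouse phenomenon occurs only inside $\overline{HT}$. We make no claim about $C^r$-approximation by tangencies.

**Corollary D.** *(i) If $\dim M=3$, the diffeomorphisms in an open and dense subset of $\mathrm{Diff}^1(M)\setminus\overline{HT}$ have finitely many quasi-attractors.*

*(ii) In any dimension, for generic $f\notin\overline{HT}$, the bundles $E^s$ and $E^u$ of [6] can both be taken non-trivial on every class that is not a sink or a source.*

**What is new.** Theorems A and B are new in dimension at least 3. They go beyond the announced results because they hold for every $C^2$ diffeomorphism. Non-hyperbolic periodic points are allowed, $E$ need not be contracted, and $\Lambda$ need not be locally maximal. Theorem C and Corollary D are essentially the announced generic statements, and for them we claim only the proof.

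Theorem A(b) fails in class $C^{1+\alpha}$, $\alpha<1$, as a Denjoy counterexample on a normally attracting circle shows.

**Method.** We use Schwartz's distortion argument [13]. From [8, 10] we take the idea of comparing the total length of a family of arcs with its projections along stable directions. We do not construct Markov boxes.

Instead, we follow the reciprocal of the length of a short arc, which evolves almost affinely. This is related to the cross-ratio estimates of one-dimensional dynamics [9]. It lets us choose arcs whose iterates have large total length but stay short for a long time. Such arcs overlap, so the orbit shadows a time shift of itself (§3). Two suitable shifts produce an invariant closed curve (§4). Sections 5 and 6 find these shifts.

## 2. Preliminaries

Sections 2–6 prove Theorem A. They use $f$ only near $\Lambda$, so we may extend $F$ to a neighbourhood and pass to its orientation double cover. Periods are at most doubled, and multipliers are unchanged or squared. Ergodic measures have ergodic lifts with the same exponent. An irrational cycle is minimal, hence equal to or disjoint from its image under the deck involution, so it projects to an irrational cycle.

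We therefore assume that $F$ is oriented by a continuous unit vector field $e$ and that $Df$ preserves this orientation. Write
$$x_k=f^k(x),\qquad a(x)=\|Df|_{F(x)}\|,\qquad D_k(x)=\|Df^k|_{F(x)}\|,\qquad S_m(x)=\sum_{k=0}^{m-1}D_k(x).$$
The letter $C$ denotes constants depending only on $f$ and $\Lambda$.

### Charts

For $\rho_0<1$ close to 1, the formula $|s|=\sum_{k\ge0}\rho_0^{-k}\|Df^ks\|/D_k(x)$ defines a continuous norm on $E$ with $|Df\,s|\le\rho_0a(x)|s|$. Write $v\in T_xM$ as $(s,u)=s+u\,e(x)$ and put $|v|=\max(|s|,|u|)$.

Call $v$ *vertical* if $u\ne0$ and $|s|\le|u|$, and *horizontal* otherwise. A pair $(x,y)$ of nearby points is called vertical or horizontal according to $\exp_x^{-1}y$.

Fix $\rho\in(\rho_0,1)$. Using a bump function, extend $\exp_{f(x)}^{-1}\circ f\circ\exp_x$ from a small ball of uniform radius to a diffeomorphism $f_x:T_xM\to T_{f(x)}M$. We can arrange that second derivatives are uniformly bounded and that $Df_x$ is everywhere as close to $Df(x)$ as we wish. Write $f_x^k$ for compositions along the orbit. The usual cone estimates hold.

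**(C1)** If $v-v'$ is vertical, so is $f_xv-f_xv'$, with the same sign of $u$. If $f_xv-f_xv'$ is horizontal, so is $v-v'$, and $|f_xv-f_xv'|\le\rho\,a(x)|v-v'|$.

**(C2)** If $|p|,|p'|\le1$, then $Df_x(v)(p,1)=\alpha\,(q,1)$ and $Df_x(v')(p',1)=\alpha'(q',1)$, where $\alpha,\alpha'>0$, $|q|,|q'|\le1$, and
$$|q-q'|\le\rho|p-p'|+C|v-v'|,\qquad|\log(\alpha/\alpha')|\le C(|p-p'|+|v-v'|).$$

**(C3)** $\|Df_x(v)\|\le a(x)(1+C|v|)$ and $|f_xv-Df(x)v|\le C|v|^2$.

**Lemma 2.1.** *There are $c_0,C_1>0$ such that, if $x\in\Lambda$ and $d(x,y)\le c_0/S_m(x)$, then for $0\le k\le m$*
$$\|Df^k(y)\|\le C_1D_k(x),\qquad d(x_k,y_k)\le C_1D_k(x)\,d(x,y).$$

*Proof.* Work on the ball $|v|\le c/S_m(x)$ with $c$ small. If $\|Df_x^t\|\le2D_t(x)$ there for all $t<k$, then $\sum_{t<k}|f_x^tv|\le2c$. By (C3), $\|Df_x^k\|\le e^{2Cc}D_k(x)\le2D_k(x)$, which closes the induction. The iterates stay in the region where $f_x$ represents $f$. ∎

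**Lemma 2.2.** *Let $\Omega(r)$ be the supremum of $\sum_{k<m}|\log a(x_k)-\log a(y_k)|$ over all $m$ and $x,y\in\Lambda$ with $\sum_{k<m}d(x_k,y_k)\le r$. Then $\Omega(r)<\infty$, and $\Omega(r)\to0$ as $r\to0$.*

*Proof.* For small $r$, the line $F(y_k)$ is spanned by a vector $(p_k,1)$ in the chart at $x_k$. By (C2), $\sum|p_k|\le C(|p_0|+r)$. By continuity of $F$, $|p_0|\to0$ uniformly as $r\to0$. The function $L\mapsto\log\|Df|_L\|$ is Lipschitz on the projective tangent bundle, so the $k$-th term is at most $C(|p_k|+d(x_k,y_k))$. This proves the limit.

For arbitrary $r$, cut $[0,m)$ into at most $C(1+r)$ intervals, each of which is a single time or has a small sum of distances. ∎

### Two situations to exclude

If Theorem A fails, one of the following holds.

**(P)** There are periodic orbits $O_n\subset\Lambda$ whose periods tend to infinity and whose multipliers along $F$ have $\limsup\le1$. We may assume that $O_n$ converges in the Hausdorff topology to a set $X$.

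**(A)** There is a non-periodic ergodic measure $\mu$ with $\chi(\mu)\le0$ whose support $X$ is not an irrational cycle.

We assume (P) or (A) and derive a contradiction.

**Lemma 2.3.** *$S_m\to\infty$ uniformly on $X$.*

*Proof.* By monotonicity and compactness it suffices to prove pointwise divergence. If $S_m(y)$ is bounded for some $y\in X$, Lemma 2.1 gives a ball $U$ around $y$ on which $\|Df^k\|\to0$ uniformly.

Let $z\in U$ be recurrent. A suitable large iterate contracts a small closed ball around $z$ into itself. So $z$ is asymptotic to a periodic orbit and, being recurrent, is periodic. Since $\operatorname{diam}f^k(U)\to0$, the ball $U$ contains at most one periodic point. This contradicts both (P) and (A). ∎

In particular, every invariant measure on $X$ has $\chi\ge0$. Fix $\delta>0$ with
$$\lambda:=\rho e^{2\delta}<1 .$$
For some $m$ we have $D_m>e^{-\delta m}$ on $X$, hence near $X$. Replace $\Lambda$ by $X$ in (A), and by $X\cup\bigcup_{n\ge n_0}O_n$ with $n_0$ large in (P). Then
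$$D_k(x)\ge C^{-1}e^{-\delta k}\qquad(x\in\Lambda,\ k\ge0).\tag{2.1}$$

**Conventions.** From now on, points and times depend on an index $n\to\infty$, which we suppress. We pass to subsequences freely. The point $x$ belongs to $O_n$ in (P), and is a non-periodic recurrent point of $X$ in (A). "Fixed" means independent of $n$. The symbols $O(1)$ and $o(1)$ may depend on fixed parameters, but the constants $C$ do not. Intervals of times are intervals of integers.

Given $x$ and a normalisation $Z>0$, define *weights* $w_k=D_k(x)/Z$ and $w(I)=\sum_{k\in I}w_k$. Since $w_kS_m(x_k)=w[k,k+m)$, Lemma 2.3 and the continuity of each $S_m$ give:
$$\text{if }w[0,N+m)=O(1)\text{ and }m\to\infty,\text{ then }\max_{k\le N}w_k\to0.\tag{2.2}$$

A finite family of non-negative numbers, depending on $n$, is *fine* if its sum is $O(1)$ and its maximum is $o(1)$.

## 3. Orbits that shadow their own shifts

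Define a continuous function $b$ on $\Lambda$ by requiring that the $u$-coordinate of $f_x(0,u)$ be $a(x)\big(u-b(x)u^2+o(u^2)\big)$. Fix $\beta>\max|b|$ and put
$$B_k=\sum_{t<k}w_t\,b(x_t).$$
Then $|B_l-B_k|\le\beta\,w[k,l)$ for $k\le l$. Throughout this section we assume:

**(H)** The family $(w_k)_{0\le k\le N}$ is fine, and $V_k=V_0+\sigma B_k$, with $\sigma=\pm1$, satisfies $\min_{k\le N}V_k\ge-o(1)$.

Fix $\eta>0$. Let $J_0\subset T_xM$ be the segment from $0$ to $\big(0,\sigma w_0/(\eta+V_0)\big)$, and let $J_k=f_x^k(J_0)$. This is a curve with vertical tangents, joining $0$ to a point $(s_k,\sigma h_k)$ with $h_k>0$.

**Lemma 3.1.** *Uniformly in $k\le N$,*
$$h_k=(1+o(1))\frac{w_k}{\eta+V_k}.$$

*Proof.* Suppose inductively that $h_t\le2w_t/\eta$ for all $t\le k$, where $k<N$. These numbers are uniformly $o(1)$. By (C3),
$$h_{t+1}=(1+o(1))\,a(x_t)h_t,\qquad|s_{t+1}|\le\rho_0a(x_t)|s_t|+Ch_t^2 .$$
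So $\xi_t=|s_t|/h_t^2$ satisfies $\xi_0=0$ and $\xi_{t+1}\le\rho\,\xi_t/a(x_t)+C$. By (2.1), $\xi_t\le C\sum_m(\rho e^\delta)^m\le C$.

Since $|s_t|\le Ch_t^2$ and the splitting is invariant, Taylor's formula gives
$$h_{t+1}=a(x_t)h_t\big(1-\sigma b(x_t)h_t+o(h_t)\big).$$
Equivalently,
$$\frac{w_{t+1}}{h_{t+1}}=\frac{w_t}{h_t}+\sigma w_tb(x_t)+o(w_t).$$
Summing gives $w_{k+1}/h_{k+1}=\eta+V_{k+1}+o(1)\ge\eta/2$. This closes the induction and proves the formula. ∎

**Lemma 3.2.** *There is $L_0\ge1$, depending only on $f$ and $\Lambda$, such that the following holds for large $n$. Every interval $W\subset[0,N]$ with $\sum_{k\in W}h_k\ge L_0$ contains times $k<k+i$ such that, for $k\le t\le N-i$,*
$$d(x_t,x_{t+i})\le C(h_t+h_{t+i})+\lambda^{t-k}.$$
*Moreover, $d(x_t,x_{t+i})\le\lambda^{t-k}$ unless the pair $(x_t,x_{t+i})$ is vertical.*

*Proof.* **Good times.** Put $A=1+3\sum_{t\ge1}e^{-\delta t}$ and $H=\sum_Wh_k\ge1$. Call $k$ *good* if $h_{k+t}\le Ae^{\delta t}h_k$ for $0\le t\le N-k$. The other times of $W$ contribute to $H$ at most
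$$A^{-1}\sum_{t\ge1}e^{-\delta t}\Big(H+t\max_{k\le N}h_k\Big)\le H/3+o(1).$$
So good times contribute at least $H/2$. Since $h_{t+1}/h_t=(1+o(1))a(x_t)$, a good time $k$ satisfies
$$\rho^tD_t(x_k)\le A\lambda^t\qquad(0\le t\le N-k).\tag{3.1}$$

**Projection.** Choose a finite $\varepsilon$-dense subset of $\Lambda$. For each of its points $z$, let $\Gamma_z$ be the geodesic segment of length $C'\varepsilon$ centred at $z$ and tangent to $F(z)$. Take $C'$ large and then $\varepsilon$ small. In the chart at any point of $\Lambda$ within $\varepsilon$ of $z$, the curve $\Gamma_z$ then has vertical tangents. Also, for $|v|\le\varepsilon$, the vectors from $v$ to the two endpoints of $\Gamma_z$ are vertical with opposite signs. The constants $C$ below do not depend on $\varepsilon$.

For each good $k$, choose $z$ within $\varepsilon$ of $x_k$. Let $\Psi$ be the $u$-coordinate of $f_{x_k}^{N-k}$. By (C1) and (C2), $\Psi$ has non-zero derivative along $J_k$ and $\Gamma_z$. For each $v\in J_k$ there is a unique $v'=\pi_k(v)\in\Gamma_z$ with $\Psi(v')=\Psi(v)$.

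Let $v_t,v'_t$ be the iterates of $v,v'$. Their difference is horizontal at time $N-k$. By (C1) and (3.1),
$$|v_t-v'_t|\le C\varepsilon\lambda^t\qquad(0\le t\le N-k).\tag{3.2}$$
For small $\varepsilon$, both sequences therefore represent true orbits of $f$.

Let $(p_t,1)$ and $(p'_t,1)$ be tangent to the iterated curves at $v_t$ and $v'_t$. By (C2) and (3.2), $\sum_t|p_t-p'_t|\le C$. In the coordinate $u$, the derivative of $\pi_k$ is $\prod_t\alpha_t/\alpha'_t$, in the notation of (C2). This product lies in $[C^{-1},C]$. Hence $\pi_k(J_k)$ has length at least $h_k/C$.

**Overlap.** Take $L_0>2C\sum_z\operatorname{length}(\Gamma_z)$. Then two good times $k<k+i$ in $W$ have projections with a common point $y$. By (3.2),
$$d(y_t,x_{k+t})\le C(h_{k+t}+\varepsilon\lambda^t),$$
and likewise with $k+i$ in place of $k$. For small $\varepsilon$, this gives the first assertion and keeps the pairs $(x_t,x_{t+i})$ inside the charts. If the pair is horizontal at time $t$, then (C1) and (3.1) bound its distance by $C\varepsilon\lambda^{t-k}\le\lambda^{t-k}$. ∎

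**Proposition 3.3.** *Assume (H). Let $W\subset[0,N]$ be an interval with $w(W)\ge c$, where $c>0$ is fixed. Suppose that $V_{k_0}=o(1)$ for some $k_0\in W$. For every fixed integer $Q\ge1$ there is a fixed $\eta>0$ such that, for large $n$, there are $k\in W$ and $0<i\le\operatorname{diam}(W)/Q$ with*
$$d(x_t,x_{t+i})\le C\Big(\frac{w_t}{\eta+V_t}+\frac{w_{t+i}}{\eta+V_{t+i}}\Big)+\lambda^{t-k}\qquad(k\le t\le N-i).$$
*The distance is at most $\lambda^{t-k}$ unless the pair is vertical.*

*Proof.* One side of $k_0$ in $W$ has weight at least $c/3$. For $k$ on that side, $V_k\le o(1)+\beta m_k$, where $m_k$ is the weight strictly between $k_0$ and $k$. By Lemma 3.1,
$$\sum_Wh_k\ge(1-o(1))\int_0^{c/3}\frac{dr}{2\eta+\beta r}.$$
For small $\eta$ this exceeds $QL_0$. Cut $W$ into $Q$ intervals of diameter at most $\operatorname{diam}(W)/Q$. Lemma 3.2 applies to one of them. ∎

## 4. Two shifts produce a closed curve

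**Lemma 4.1.** *There is a constant $K\ge1$ such that no sequence $(x,i,j)$ with $0<i<j$ and $j\to\infty$ satisfies both of the following.*

1. *The families $d(x_t,x_{t+i})$ and $d(x_t,x_{t+j})$, $0\le t\le j$, are fine.*
2. *The pair $(x,x_i)$ is vertical and $d(x,x_i)\ge K\,d(x,x_j)$.*

*Proof.* Suppose that such a sequence exists.

**Polygons.** Reversing the orientation of $F$ if necessary, assume that $\exp_x^{-1}x_i$ has $u>0$. If $K$ is large, both ordered pairs $(x,x_i)$ and $(x_j,x_i)$ are represented by vectors with $u>0$ and $|s|\le2u$. By (1) and (C3), for $t\le j$ their $t$-th iterates satisfy
$$u>0,\qquad|s|/u\le\min\big(2,\ 2\rho^t+o(1)\big).\tag{4.1}$$

Let $\Sigma_n$ be the oriented graph with vertices $i,\dots,i+j-1$ and an edge from each $k$ to $k+i\bmod j$. It is a disjoint union of circles. Define $\gamma_n:\Sigma_n\to M$ by sending $k$ to $x_k$ and edges to short geodesics. The edges are
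$$(x_k,x_{k+i})\quad(i\le k<j)\qquad\text{and}\qquad(x_{j+t},x_{i+t})\quad(0\le t<i).$$
They are iterates of the two pairs above, so their lengths form a fine family.

By (4.1), the coordinate $u$ of a small chart increases strictly along all edges in that chart. So each circle has length bounded below. We may therefore assume that the number of circles is constant and that their lengths converge. Using constant-speed parametrisations, identify $\Sigma_n$ with a fixed union of circles $\Sigma$.

A subsequence of $\gamma_n$ converges uniformly to a map $\gamma:\Sigma\to\Lambda$. By (4.1), the edge directions approach $e$ outside a set of vanishing length. Hence, on each circle, $\gamma'$ is a positive constant multiple of $e\circ\gamma$. Thus $\gamma$ is a $C^1$ immersion tangent to $F$. Put $Y=\gamma(\Sigma)$.

**Invariance.** The map $k\mapsto k+1\bmod j$ extends, affinely on edges, to an orientation-preserving homeomorphism $\varphi_n$ of $\Sigma$. It permutes the circles cyclically, and every point has period exactly $j$.

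All but two edges are sent to their next iterate, so their lengths change by bounded factors. The two exceptional edges and their images have length $o(1)$. After extraction, $\varphi_n^{\pm1}$ therefore converge uniformly to $\varphi^{\pm1}$ for a homeomorphism $\varphi$. Since $d(x_i,x_{i+j})\to0$, we have $\gamma\circ\varphi=f\circ\gamma$. In particular $\varphi$ is a $C^1$ diffeomorphism.

**Attraction.** A hyperbolic periodic point of $\varphi$ would give periodic points of bounded period for $\varphi_n$, so there is none. An ergodic measure of a circle diffeomorphism with non-zero exponent is carried by a hyperbolic periodic orbit. Hence all invariant measures of $\varphi$ have exponent zero.

It follows that $\frac1k\log D_k\to0$ uniformly on $Y$. By domination, $E$ is uniformly contracted on $Y$. Its local stable manifolds form a continuous family of codimension-one discs transverse to $\gamma$. By the intermediate value theorem they cover a neighbourhood of $Y$. Every recurrent point in this neighbourhood thus lies in $Y$.

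In (P), this gives $O_n\subset Y$ for large $n$. In (A), it gives $\mu(Y)>0$, and so $X=Y$.

**Rotation number.** Consider the return map of $\varphi$ to one circle. If its rotation number is rational, all recurrent points of $Y$ are periodic with bounded period. This contradicts both (P) and (A).

Suppose it is irrational. Extend $\gamma$ to a local diffeomorphism from an abstract tubular neighbourhood of $\Sigma$, and pull back the smooth structure. Near $\Sigma$, the map $f$ lifts to a $C^2$ diffeomorphism extending $\varphi$. The submanifold $\Sigma$ is 2-normally hyperbolic, hence $C^2$ [7, Theorem 4.1]. By Denjoy's theorem, $\varphi$ is conjugate to a minimal translation of a group $\mathbb Z/q\times S^1$.

The relation $\gamma(\zeta)=\gamma(\zeta')$ is closed and invariant under this translation, hence under all translations. Its classes are therefore the cosets of a subgroup, which is finite because $\gamma$ is an immersion. So $\gamma$ is a finite covering of an embedded curve, and $Y$ is an irrational cycle. This again contradicts both (P) and (A). ∎

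## 5. Almost closed orbit segments

Call $(x,j)$ *almost closed* if
$$\Delta:=d(x,x_j)\,S_j(x)\to0\qquad\text{and}\qquad\limsup D_j(x)\le1 .$$

**Proposition 5.1.** *Situation (P) is impossible. In situation (A), if $G\subset X$ is a fixed compact set without periodic points, there is no almost closed $(x,j)$ with $d(x,G)\to0$.*

*Proof.* In (P), let $j$ be the period of $x$, so that $(x,j)$ is almost closed with $\Delta=0$. In (A), suppose that $(x,j)$ is as in the statement.

**Step 1: almost periodicity.** Normalise by $Z=S_j(x)$. For every fixed $p$ we have $w[0,pj)=O(1)$ and, for $k\le pj$,
$$d(x_k,x_{k+j})\le C_1\Delta w_k,\qquad w_{k+j}=(1+o(1))D_j(x)\,w_k\le2w_k.\tag{5.1}$$
Indeed, if $w[0,pj)=O(1)$, then Lemma 2.1 with $m=pj$ and $y=x_j$ gives the first estimate. Lemma 2.2 gives the second, which implies $w[0,(p+1)j)=O(1)$.

**Step 2: a minimal choice of $j$ in (A).** We first show that $D_j(x)\to1$. Otherwise, along a subsequence, (5.1) gives a fixed $p$ with $C_1D_{pj}(x)\le\frac12$. It also gives $d(x,x_{pj})S_{pj}(x)\to0$. By Lemma 2.1, $f^{pj}$ contracts the ball of radius $c_0/S_{pj}(x)$ around $x$ into itself. This is impossible for a non-periodic recurrent point.

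Choose positive sequences $\theta,\theta'\to0$ with $\theta'\ge4\Omega(\sqrt\theta)$ and
$$d(x,x_j)S_j(x)\le\theta,\qquad|\log D_j(x)|\le\theta'.\tag{5.2}$$
Replace $j$ by the least positive integer satisfying (5.2). The new segment is almost closed, so Step 1 applies to it. Also $j\to\infty$, because $d(x,x_j)\to0$, $d(x,G)\to0$, and $G$ has no periodic points.

**Step 3: a much shorter shift.** We now treat (P) and (A) together. Put $K_1=4C_1K$ and $K_2=4K_1+3C_1$, and fix an integer $Q>\max(2,4K_2)$.

By (2.2), the family $(w_k)_{k\le9j}$ is fine. By (5.1) and the continuity of $b$,
$$B_{k+j}=T(B_k)+o(1)\quad(k\le8j),\qquad\text{where }T(y)=B_j+D_j(x)\,y .$$
Let $B^-$ and $B^+$ be the minimum and maximum of $B_k$ on $[0,j]$. Then
$$\big(B^--T(B^-)\big)+\big(T(B^+)-B^+\big)=(D_j(x)-1)(B^+-B^-)\le o(1).$$
So, along a subsequence, either $T(B^-)\ge B^--o(1)$ or $T(B^+)\le B^++o(1)$. Put $V_k=B_k-B^-$ in the first case and $V_k=B^+-B_k$ in the second.

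Since $T$ is increasing with slope at most 2, induction over the nine periods gives $V_k\ge-o(1)$ on $[0,9j]$. Apply Proposition 3.3 with $N=9j$ and $W=[0,j]$. We obtain $0<i\le j/Q$ such that the family
$$d'_t:=d(x_t,x_{t+i}),\qquad2j\le t\le8j,$$
is fine.

**Step 4: its displacement is small.** We claim that, for large $n$,
$$d'_t\le K_1\Delta(w_t+w_{t+i})\qquad(2j\le t\le3j).\tag{5.3}$$
Suppose that this fails at some $t$, along a subsequence. By (5.1) and the triangle inequality, $d'_{t+j}\ge d'_t/2>0$. If the pair $(x_{t+j},x_{t+j+i})$ were horizontal, (C1) would give
$$d'_{t+j}\le C\rho^jD_j(x_t)\,d'_t\le2C\rho^jd'_t,$$
which is false for large $j$. So the pair is vertical. Moreover,
$$K\,d(x_{t+j},x_{t+2j})\le2KC_1\Delta w_t\le d'_t/2\le d'_{t+j}.$$
Thus $(x_{t+j},i,j)$ contradicts Lemma 4.1. This proves (5.3).

In (P) we have $\Delta=0$, while $d'_t>0$ because $0<i<j$. So (P) is impossible.

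**Step 5: contradiction with minimality in (A).** By (5.1), (5.3) and the triangle inequality,
$$d(x_t,x_{t+i})\le K_2\Delta(w_t+w_{t+i})\qquad(0\le t\le j).\tag{5.4}$$
Hence $\sum_{t<j}d(x_t,x_{t+i})$ and $\sum_{t<j}d(x_t,x_{t+j})$ are both at most $\sqrt\theta$ for large $n$. By Lemma 2.2, for $t\le j$,
$$|\log D_i(x_t)-\log D_i(x)|\le\theta'/4,\qquad|\log D_j(x_t)-\log D_j(x)|\le\theta'/4 .$$
The identity $\sum_{t<j}\log D_i(x_t)=\sum_{t<i}\log D_j(x_t)$ now yields
$$|\log D_i(x)|\le\frac{\theta'}4+\frac ij\cdot\frac{5\theta'}4\le\theta' .$$
In particular $w_{t+i}/w_t\to1$ uniformly for $t\le j$. Therefore $S_j(x)\ge S_{Qi}(x)\ge(Q-o(1))S_i(x)$. By (5.4) at $t=0$,
$$d(x,x_i)S_i(x)\le\frac{3K_2\Delta}{Q-o(1)}\le\theta .$$
So $i<j$ satisfies (5.2), contradicting the choice of $j$. ∎

This proves Theorem A(a).

## 6. Non-periodic measures

Assume (A). Fix a compact set $G\subset X$ without periodic points and with $\mu(G)>0$.

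**Lemma 6.1.** *There is a sequence $(x,N)$, with $N\to\infty$ even, such that $S_{N/2}(x)\ge\frac14S_N(x)$ and, uniformly for $k\le N$,*
$$\#\{0\le t<k:\ x_t\in G\}=k\,\mu(G)+o(N).$$

*Proof.* By Birkhoff's theorem, for almost every $z$ the counting property holds along both sequences $(z,2^n)$ and $(z_{-2^n},2^n)$. Suppose that, for almost every $z$, the inequality fails for all large $n$ along both sequences. Put
$$S^-_N(z)=\sum_{k=1}^ND_{-k}(z)=\frac{S_N(z_{-N})}{D_N(z_{-N})}.$$
Then $S_N(z)>4S_{N/2}(z)$ and $S^-_N(z)<\frac43S^-_{N/2}(z)$ for all large $N=2^n$. By monotonicity, $S_N(z)/N\to\infty$ and $S^-_N(z)/N\to0$ along all integers.

Choose $N_0$ and a set $A$ of positive measure on which $S_N>N>S^-_N$ for all $N\ge N_0$. Since $\mu$ is non-periodic, we can shrink $A$ so that its first return time $R$ is at least $N_0$. Kac's formula gives
$$\int_A\log D_{R(z)}(z)\,d\mu=\chi(\mu)\le0 .$$
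So some $z\in A$ has $D_R(z)\le1$. But then $R<S_R(z)=D_R(z)S^-_R(z_R)<R$, a contradiction. ∎

Fix such a sequence and normalise by $Z=S_N(x)$. By (2.2), the family $(w_k)_{k\le0.99N}$ is fine.

**Lemma 6.2.** *Let $0\le t_1<t_2<t_3\le0.99N$, with $w[t_1,t_2)$ and $(t_3-t_2)/N$ bounded away from zero. Along no subsequence is there a positive integer $j=o(N)$ for which the family $d_t=d(x_t,x_{t+j})$, $t_1\le t<t_3$, is fine.*

*Proof.* Suppose otherwise, and let $\kappa$ be a fixed bound for $\sum d_t$. Let $I_m=[t_1+mj,\,t_1+(m+1)j)$, $0\le m<R$, be the blocks of this form contained in $[t_1,t_3)$. Then $R\to\infty$. By Lemma 2.2,
$$|\log D_j(x_t)-\log D_j(x_{t'})|\le\Omega\Big(\sum_{t\le r<t'}d_r\Big)\qquad(t_1\le t\le t'<t_3).\tag{6.1}$$

**A block without expansion.** Fix $\theta>0$. Call $m\le R-3$ *calm* if the sum of $d_t$ over $I_m\cup I_{m+1}\cup I_{m+2}$ is at most $\theta$. At most $3\kappa/\theta$ of these indices are not calm. We claim that, for large $n$, there are a calm $m$ and $t\in I_m$ with $D_j(x_t)\le e^\theta$.

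Otherwise $w(I_{m+1})\ge e^\theta w(I_m)$ for every calm $m$. By (6.1), $w(I_{m+1})\ge e^{-\Omega(\kappa)}w(I_m)$ for the remaining indices. Summing a geometric series gives
$$w(I_0\cup\dots\cup I_m)\le O(1)\,w(I_m)\qquad(m\le R-3).$$
The number of such blocks inside $[t_2,t_3)$ tends to infinity, so one of them has weight $o(1)$. This forces $w[t_1,t_2)\to0$, a contradiction. The claim follows.

Now let $\theta\to0$ slowly. Using (6.1), we obtain three consecutive blocks $I_m,I_{m+1},I_{m+2}$ on which
$$\sum d_t=o(1)\qquad\text{and}\qquad D_j(x_t)\le1+o(1).$$

**A base point near $G$.** By Lemma 6.1, the union of all the blocks contains at least $\mu(G)Rj/2$ visits to $G$. Since $\max d_t\to0$, this implies $j\to\infty$. At least $\mu(G)j/2$ residue classes mod $j$ contain a visit. On one of these classes, the sum of the $d_t$ is at most $2\kappa/(\mu(G)j)=o(1)$. Let $t$ be its representative in $I_{m+1}$. Then $d(x_t,G)\to0$.

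**The segment $(x_t,j)$ is almost closed.** Suppose first that $(x_t,x_{t+j})$ is vertical. It then remains vertical. By (C3), its $u$-coordinate is multiplied by $a(x_r)(1+O(d_r))$ at time $r$. Thus $d_{t+k}\ge C^{-1}D_k(x_t)d_t$ for $k<j$, and
$$d_tS_j(x_t)\le C\sum_{k<j}d_{t+k}\to0 .$$

Suppose instead that the pair is horizontal. Applying (C1) on $[t-j,t]$ gives $d_t\le C\rho^j$. By (2.1), $D_k(x_t)=D_j(x_t)/D_{j-k}(x_{t+k})\le Ce^{\delta j}$ for $k<j$. Hence
$$d_tS_j(x_t)\le Cj(\rho e^\delta)^j\to0 .$$
In both cases we contradict Proposition 5.1. ∎

### Proof of Theorem A(b)

Pass to a subsequence along which the probabilities giving mass $w_k$ to $k/N$, $0\le k<N$, converge to a measure $\tau$ on $[0,1]$. Fix $r_*\in(0.9,0.95)$ that is not an atom of $\tau$, and put $t_*=\lfloor r_*N\rfloor$. We may assume that
$$\max_{k\le t_*}|B_k-B_{t_*}|\to\beta_0\ge0 .$$

**Case 1: $\beta_0>0$.** Let $k_0$ attain the maximum. Put $V_k=\sigma(B_k-B_{k_0})$, choosing the sign so that $V_{t_*}>0$. Then $V_k\ge0$ on $[0,t_*]$ and $V_{t_*}\to\beta_0$.

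Put $m_0=\beta_0/(4\beta)$. We have $w[k_0,t_*)\ge4m_0-o(1)$. So there are times $k_0<t_0<t_1<t_2=t_*$ with
$$w[k_0,t_0)\ge m_0,\qquad w[t_0,t_1)\to m_0,\qquad w[t_1,t_2)\to m_0 .$$
Since individual weights tend to zero, $t_1-t_0\to\infty$.

Fix $\zeta\in(0,0.01)$ with $\tau[r_*,r_*+2\zeta]<m_0$. Put $t_3=t_*+\lfloor\zeta N\rfloor$ and $N'=t_*+\lfloor2\zeta N\rfloor$. For large $n$ we have $V_k\ge\beta_0/2$ on $[t_1,N']$.

Apply Proposition 3.3 on $[0,N']$ with $W=[k_0,t_0)$. For each fixed $Q>2/\zeta$ and large $n$, it gives $0<i\le N/Q$ with
$$d(x_t,x_{t+i})\le\frac C{\beta_0}(w_t+w_{t+i})+\lambda^{t-t_0}\qquad(t_1\le t<t_3).$$
The constants here do not depend on $Q$. Letting $Q\to\infty$ slowly gives a fine family with $i=o(N)$. This contradicts Lemma 6.2.

**Case 2: $\beta_0=0$.** Since $B_0=0$, we have $B_k=o(1)$ uniformly on $[0,t_*]$. By Lemma 6.1, there are $t_0<t_1<t_2=N/2$ such that each of $[0,t_0)$, $[t_0,t_1)$ and $[t_1,t_2)$ has weight at least $1/16$. Again $t_1-t_0\to\infty$. Put $t_3=\lfloor0.7N\rfloor$.

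Apply Proposition 3.3 on $[0,t_*]$ with $V=B$ and $W=[0,t_0)$. For each fixed $Q\ge100$ it gives $0<i_Q\le N/Q$ such that the family
$$d(x_t,x_{t+i_Q}),\qquad t_1\le t\le0.8N,$$
is fine. The horizontal pairs contribute $o(1)$ to its sum. Put
$$L_Q=\sum_{t_1\le t<t_3}d(x_t,x_{t+i_Q}).$$

Lemma 6.2 has two consequences. First, $j:=i_{100}$ satisfies $\liminf j/N>0$. Second, $\liminf_nL_Q\to\infty$ as $Q\to\infty$, since otherwise a diagonal subsequence would give a fine family with shift $o(N)$.

We can therefore fix $Q$ so large that, for large $n$,
$$i:=i_Q<j\qquad\text{and}\qquad L_Q\ge KL_{100}+1 .$$
Then for some $t\in[t_1,t_3)$ the pair $(x_t,x_{t+i})$ is vertical and $d(x_t,x_{t+i})\ge K\,d(x_t,x_{t+j})$. Since $t+j\le0.8N$, the triple $(x_t,i,j)$ contradicts Lemma 4.1.

So (A) is impossible, and Theorem A is proved. ∎

## 7. Diffeomorphisms far from tangencies

Call an ergodic measure *non-expanding* if it has no positive Lyapunov exponent. We use the following consequence of Wen's theorem [14], in the form for ergodic measures given in [2, Corollary 1.3].

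> If $f\notin\overline{HT}$, there are a $C^1$-neighbourhood $\mathcal U$ of $f$, integers $\ell,\nu\ge1$ and $c>0$ such that every non-expanding measure $\mu$ of every $g\in\mathcal U$ is of one of two types:
>
> (I) $\int\log\|Dg^\nu\|\,d\mu\le-c$;
>
> (II) $\operatorname{supp}\mu$ has an $\ell$-dominated splitting $E\oplus F$ with $\dim F=1$.

We also use three standard facts.

* An ergodic measure whose exponents are all negative is carried by a sink.
* Let $\Lambda_\ell(g)$ be the union of the orbits that have a splitting as in (II). The set of pairs $(g,x)$ with $x\in\Lambda_\ell(g)$ is closed, and the splitting is continuous on it [1, Appendix B].
* A sink or an irrational cycle has a trapping neighbourhood in which, for every $C^1$-close map, the maximal invariant set is its continuation [7, Theorem 4.1].

**Lemma 7.1.** *Let $f\notin\overline{HT}$ be $C^2$, let $g_n\to f$ in the $C^1$ topology, and let $\mu_n$ be a non-expanding measure of $g_n$. Suppose that all $\mu_n$ are of type (I), or that all periodic points of $f$ are hyperbolic. Then a subsequence of $(\mu_n)$ is carried by the continuations of a single sink or irrational cycle of $f$.*

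*Proof.* We may assume that all $\mu_n$ have the same type and converge to a measure $\mu$.

For type (I), $\int\log\|Df^\nu\|\,d\mu<0$. By ergodic decomposition, $\operatorname{supp}\mu$ contains a sink.

For type (II), $\mu$ is carried by $\Lambda_\ell(f)$ and $\chi(\mu)\le0$. So $\operatorname{supp}\mu$ carries an ergodic measure with $\chi\le0$. By Theorem A(b) and the hyperbolicity of periodic points, $\operatorname{supp}\mu$ contains a sink or an irrational cycle.

In either case, for large $n$, $\mu_n$ gives positive mass to the corresponding trapping neighbourhood. By ergodicity it is carried by the continuation. ∎

**Proof of Theorem B.** The measures of $f$ of type (I) are carried by sinks. By Lemma 7.1 with $g_n=f$, there are only finitely many of them. The measures of type (II) are carried by the compact set $\Lambda_\ell(f)$, to which Theorem A applies. This proves the first assertion. For sources, apply it to $f^{-1}$.

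Sinks and sources are therefore isolated points of $\operatorname{Fix}(f^m)$ for a single $m$. This set is finite if all periodic points are hyperbolic. If $f$ is real analytic, it is a compact analytic set and has finitely many isolated points. ∎

**Proof of Theorem C.** Any non-empty open subset $\mathcal V$ of $\mathrm{Diff}^1(M)\setminus\overline{HT}$ contains a $C^2$ Kupka–Smale diffeomorphism $f$. Every sink or irrational cycle carries a non-expanding measure. So Lemma 7.1 with $g_n=f$ shows that $f$ has finitely many sinks and irrational cycles. The same lemma then gives a $C^1$-neighbourhood of $f$, contained in $\mathcal V$, in which every non-expanding measure is carried by one of their continuations.

Within this neighbourhood, perturb $f$ near the cycles so that the return maps to the circles become Morse–Smale. This property persists under further small perturbations, because the invariant circles vary continuously in the $C^1$ topology. We obtain a non-empty open subset of $\mathcal V$ on which the non-expanding measures are exactly those carried by the continuations of finitely many sinks.

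The assertion about sinks thus holds on an open and dense set. Intersecting this set with its image under $f\mapsto f^{-1}$ completes the proof. ∎

**Proof of Corollary D.** For (i), Theorem C excludes the second alternative of [4, Theorem B] on an open and dense set.

For (ii), let $f$ satisfy both [6] and Theorem C. On a class that is not a sink, every ergodic measure has positive top exponent. If $E^u$ is trivial, then $k\ge1$ and the exponent along $E^c_k$ is positive for every invariant measure. So $E^c_k$ is uniformly expanded and can be taken as $E^u$. The argument for $E^s$ is symmetric. ∎
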